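\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\Ol}{O(\ell^{-\infty})}

\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\title[Bulk-edge correspondence without conservation laws]{The bulk-edge correspondence without conservation laws}
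\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no finite-range many-body interaction can gap an interface between two insulators with different Chern numbers. The interaction may be strong and disordered, and it need not conserve charge. The result extends to chiral superconductors and to interacting bulks in the same phases. The proof converts a hypothetical gap into an equilibrium state that carries a net current of heat.
\end{abstract}

\maketitle

\section{Introduction}

When two insulators with different Chern numbers meet, their interface carries states at every energy of the bulk gap. This is the spectral content of the bulk-edge correspondence. For independent electrons it is now a theorem in great generality. For instance, Drouot \cite{D21} proved it for elliptic operators that are periodic on each side of an arbitrary transition layer.

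Physics predicts much more. The interface should stay gapless when the electrons interact, however strongly, and even when it exchanges charge with a superconductor. Most topological edges lose their protection once some symmetry is broken. Chiral edges are believed to need no symmetry at all \cite{RG00,K06,L13}. The rigorous results on interacting edges that we know of rely on a conserved charge or on weak coupling.

In this work we prove the prediction for lattice fermions. We use no translation invariance, no smallness, and no effective description of the edge. The only conserved quantities are energy and fermion parity, which every fermionic Hamiltonian has.

\subsection{Setting and main result}\label{sec:11}
Let $\AAA$ be the algebra of canonical anticommutation relations over $\ell^2(\Z^2,\C^m)$. It is generated by $c^*(f)$ and $c(f)$, with $\{c(f),c^*(g)\}=\lr{f,g}$. An element is \emph{even} if it is invariant under $c(f)\mapsto -c(f)$, and a state is even if it vanishes on odd elements. A \emph{Hamiltonian} is a formal sum
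\begin{equation}\label{eq:H}
H=\sum_{x\in\Z^2}H_x,
\end{equation}
where the $H_x$ are even, selfadjoint, uniformly bounded, and supported within a fixed distance of $x$.

The bulk materials are described by two bounded, finite-range, selfadjoint operators $h_+$, $h_-$ on $\ell^2(\Z^2,\C^m)$, with $0\notin\sigma(h_\pm)$. They need not be periodic. Their Fermi projections $P_\pm=\1_{(-\infty,0)}(h_\pm)$ have exponentially decaying kernels. Any projection $P$ with this property has an integer Chern number
\[
\Ch(P)=2\pi i\,\Tr\Big(P\big[[P,\1_{x_1\ge0}],[P,\1_{x_2\ge 0}]\big]\Big).
\]
We say that $H$ is a \emph{junction} of $h_-$ and $h_+$ if for some $w>0$,
\begin{equation}\label{eq:junction}
[H,c^*(f)]=c^*(h_\pm f)\quad\text{when $f$ is finitely supported in } \{\pm x_2\ge w\}.
\end{equation}
Inside the strip $|x_2|<w$, the Hamiltonian is arbitrary.

A state $\omega$ is a \emph{ground state} if $\omega(A^*[H,A])\ge0$ for all local $A$. In its GNS representation, with cyclic vector $\Omega$, the dynamics is generated by an operator $H_\omega\ge0$ such that $H_\omega A\Omega=[H,A]\Omega$. We call $\omega$ \emph{gapped} if $0$ is a simple isolated eigenvalue of $H_\omega$. This does not require $H$ to have a unique ground state, so it covers edges that are gapped by spontaneous symmetry breaking.

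Our main result is:

\begin{theorem}\label{thm:1}
Assume that $\Ch(P_+)\ne\Ch(P_-)$. For every junction $H$ of $h_-$ and $h_+$, and every even ground state $\omega$ of $H$,
\[
0\in\sigma_{\rm ess}(H_\omega).
\]
\end{theorem}

Thus there are infinitely many independent states below every positive energy. This has a consequence for finite samples, such as tori.

\begin{cor}
Let $H$ be as in Theorem \ref{thm:1}. Let $H^{(n)}$ be even Hamiltonians of finitely many modes such that, for each local $A$, $[H^{(n)},A]=[H,A]$ when $n$ is large. Then their eigenvalues $\lambda_0^{(n)}\le\lambda_1^{(n)}\le\dots$ satisfy $\lambda_k^{(n)}-\lambda_0^{(n)}\to0$ for every $k$.
\end{cor}

The bulks may interact as well. An automorphism $\alpha$ of $\AAA$ is \emph{locally generated} if it is the time-one evolution of a sum $\sum_B\Phi_B(t)$. Here $B$ runs over lattice squares, and $\Phi_B(t)$ is even, selfadjoint, supported in $B$ and piecewise continuous in $t$, with $\|\Phi_B(t)\|=O(\lr{\operatorname{diam}B}^{-\infty})$. Two states are \emph{in the same phase} if they differ by such an automorphism. This is the case along smooth gapped paths of ground states \cite{BMNS12,BTW25}. Let $\psi_\pm$ be the Fermi sea of $h_\pm$, that is, the quasi-free state with density $P_\pm$.

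\begin{theorem}\label{thm:2}
If $\psi_+$ and $\psi_-$ are in the same phase, then $\Ch(P_+)=\Ch(P_-)$.
\end{theorem}

\begin{theorem}\label{thm:3}
Let $\omega_\pm$ be in the same phase as $\psi_\pm$. Let $\omega$ be an even gapped ground state of a Hamiltonian \eqref{eq:H}. Assume that
\[
|\omega(A)-\omega_\pm(A)|\le O(|x_2|^{-\infty})\|A\|
\]
when $\pm x_2>0$ and $A$ is supported within distance $|x_2|/2$ of $x$. Then $\Ch(P_+)=\Ch(P_-)$.
\end{theorem}

These results also hold for superconducting bulks. Such a bulk has the form $\frac i4\sum A_{ab}\gamma_a\gamma_b$, with $\gamma_a$ Majorana operators and $A$ real and antisymmetric. Take two copies of the whole system and set $c_a=(\gamma_a+i\gamma_a')/2$. The bulk becomes $\sum iA_{ab}c_a^*c_b$, and the theorems apply with $h=iA$.

\subsection{Strategy}
For an operator $0\le Q\le1$ on the one-particle space, set
\begin{equation}\label{eq:N}
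N_x(Q)=\sum_{\delta}\Big(c^*\big((1-Q)\delta\big)c\big((1-Q)\delta\big)+c(Q\delta)c^*(Q\delta)\Big)\ \ge0,
\end{equation}
where $\delta$ runs over the basis vectors at the site $x$. When $Q$ is a Fermi projection, $N_x(Q)$ counts particles and holes near $x$. All our results follow from:

\begin{theorem}\label{thm:4}
Let $\omega=\omega_0\circ\alpha$, where $\omega_0$ is an even gapped ground state of a Hamiltonian \eqref{eq:H} and $\alpha$ is locally generated. Assume that, uniformly in $x_1$,
\begin{equation}\label{eq:bulk}
\omega\big(N_x(P_\pm)\big)=O(|x_2|^{-\infty})\quad\text{as } x_2\to\pm\infty.
\end{equation}
Then $\Ch(P_+)=\Ch(P_-)$.
\end{theorem}

After folding the plane, we have a gapped edge of a bulk with Chern number $\nu=\Ch(P_+)-\Ch(P_-)$. Consider a long rectangle with this edge at the bottom and a free edge at the top. At inverse temperature $\beta$, the free edge carries an energy current of size $\pi|\nu|/(12\beta^2)$. In equilibrium the total current through a vertical cut is zero. If the bottom edge carries none, then $\nu=0$.

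The difficulty is that a gap says little about thermal states. It constrains only local perturbations of $\omega$. The edge could have a second, gapless phase with the same energy density, and that phase would dominate at every positive temperature.

We therefore discard the original Hamiltonian and build a new one from the state. In \S\ref{sec:3} we pair $\omega$ with a conjugate copy, which makes the system one-dimensional. We then construct local tests that $\omega$ passes, and such that the entropy of \emph{any} state is bounded linearly by its number of failed tests. In \S\ref{sec:4} we use these tests as energy penalties along the bottom edge. The linear bound freezes that edge, and the one-particle bulk-edge correspondence computes the current on the other.

\subsection{Relation to earlier work}
For independent particles, we refer to \cite{H93,KRS02,EG02,EGS05,D21}, and to \cite{DSZ24,BY26} for recent results on curved interfaces and mobility gaps. We use the theorem of Elbau and Graf \cite{EG02} as an input.

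With a conserved charge, the Hall conductance is defined for interacting ground states \cite{HM15,BBDF20}, and it takes the same value on both sides of a gapped charge-conserving interface \cite{KS20}. Edge transport at weak coupling is analyzed in \cite{AMP18,MP22}. These methods do not reach strong interactions that violate charge conservation.

The idea that heat currents protect chiral edges comes from Kane--Fisher \cite{KF97}, Read--Green \cite{RG00} and Kitaev \cite[Appendix D]{K06}. Kapustin and Spodyneiko \cite{KSp19,KSp20} combined it with the absence of net energy currents in equilibrium. Our \S\ref{sec:4} follows their line of thought. Those arguments take for granted that a gapped system is nearly in its ground state at low temperature. Section \ref{sec:3} supplies a substitute for this assumption.

The closest rigorous results without symmetry are due to Sopenko. He constructed an index of invertible bulk phases that detects the Chern number of a superconductor modulo $48$ \cite{S24}, and a refinement that conjecturally encodes the full chiral central charge \cite{S25}. Theorem \ref{thm:2} should be compared with these works; we reach it by a different route. They concern bulk phases rather than the spectrum of a given interface. To our knowledge, Theorems \ref{thm:1} and \ref{thm:3} are new.

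Several of our tools are adapted from quantum information. Lemma \ref{lem:dec} is a relative of the one-dimensional area laws \cite{H07,BH15,C18}. We prove it from scratch, because our system has unbounded width and only superpolynomial tails. The functional $\Delta$ of \S\ref{sec:32} appears in \cite{SKK20}; see also \cite{PH11}. Averaging over an inverse state to obtain a parent Hamiltonian is an idea we learned from \cite{KSY21}.

\subsection{Perspectives}
The corollary gives no rate. Conformal field theory predicts $\lambda_1-\lambda_0=O(1/L)$ for an edge of length $L$. Our proof also uses that each site has finitely many orbitals, so it does not cover the continuous models of \cite{D21}. Finally, it needs a reference edge whose heat current is computable. It would be very interesting to treat fractional quantum Hall bulks.

\subsection{Notations}
\begin{itemize}
\item Distances $d(\cdot,\cdot)$ use the sup norm, $\lr t=1+|t|$, and $\Hh=\{x\in\Z^2:x_2\ge0\}$.
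\item $\AAA(E)$ and $\AAA(X)$ are the algebras generated by the modes in a subspace $E$ or in a set of sites $X$. The restriction of a state $\rho$ to $\AAA(X)$ is $\rho_X$.
\item $G_\rho$ is the one-particle density: $\lr{g,G_\rho f}=\rho(c^*(f)c(g))$. We write $d\Gamma(k)=\sum k_{ab}c_a^*c_b$, so that $\rho(d\Gamma(k))=\Tr(kG_\rho)$.
\item $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.
\item $\ell$ is a large integer. Constants $C,\kappa>0$ may change from line to line. Like the bounds $\Ol$, they are uniform in $\ell$ and in horizontal positions.
\end{itemize}

\section{Reduction to a chain}\label{sec:2}

We first collect facts on locality and entropy. We then deduce the results of \S\ref{sec:11} from Theorem \ref{thm:4}, and put that theorem in one-dimensional form.

\subsection{Locality}
If $\alpha$ is locally generated and $V$ is a set of sites, let $\alpha_V$ be generated by the terms with $B\subset V$. We use the fermionic Lieb--Robinson bounds \cite{NSY18} in two forms. First, let $\alpha^{t,s}$ be the evolution defining $\alpha$ or $\alpha_V$. For $A\in\AAA(Y)$ even, $W\in\AAA(X)$, and every $N$,
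\begin{equation}\label{eq:LR1}
\|[A,\alpha^{t,s}(W)]\|\le C_N\|A\|\|W\|\sum_{y\in Y}\lr{d(y,X)}^{-N}.
\end{equation}
Second, let $A(t)$ be the evolution of $A\in\AAA(X)$ under \eqref{eq:H}, and let $W\in\AAA(Z)$ with $d(X,Z)\ge b>0$. If $A$ and $W$ have definite parity, their graded commutator satisfies
\begin{equation}\label{eq:LR2}
\|[A(t),W]_{\rm gr}\|\le C|X|\,\|A\|\|W\|\,(e^{C|t|}-1)e^{-b}.
\end{equation}

Duhamel's formula bounds $\|\alpha(W)-\alpha_V(W)\|$ by the commutators \eqref{eq:LR1} with $A=\Phi_B$, $B\not\subset V$. Each such $B$ contains a point outside $V$. Summing over $B$ gives
\begin{equation}\label{eq:trunc}
\|\alpha(W)-\alpha_V(W)\|\le C_N\|W\|\sum_{y\notin V}\lr{d(y,X)}^{-N},\qquad W\in\AAA(X).
\end{equation}

For any ground state, $e^{itH_\omega}$ belongs to the weak closure of $\AAA$ in the GNS representation \cite[Proposition 5.3.19]{BR97}. Hence gapped ground states are pure. They also cluster exponentially \cite{HK06}. We recall the proof, since we need odd observables with arbitrary supports.

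\begin{lem}\label{lem:clust}
Let $\omega_0$ be an even gapped ground state. If $A\in\AAA(X)$, $W\in\AAA(Z)$ and $d(X,Z)\ge b>0$, then
\[
|\omega_0(AW)-\omega_0(A)\omega_0(W)|\le C|X|e^{-\kappa b}\|A\|\|W\|.
\]
\end{lem}

\begin{proof}
We can assume that $A$, $W$ have norm one and the same parity, and that $\omega_0(A)=0$. Let $\gamma$ be the gap. Then $F(t)=\omega_0([A(t),W]_{\rm gr})$ equals $\int e^{-it\lambda}d\mu(\lambda)$, where $\mu$ has total variation at most $2$, vanishes on $(-\gamma,\gamma)$, and satisfies $\mu(\R)=0$ and $\mu([\gamma,\infty))=\omega_0(AW)$. Therefore
\[
\frac{i}{2\pi}\int F(t)e^{-t^2/4b}\frac{dt}t=\frac12\int\operatorname{erf}(\sqrt b\,\lambda)\,d\mu(\lambda)=\omega_0(AW)+O(e^{-b\gamma^2}).
\]
We bound the left side by \eqref{eq:LR2} for $|t|\le\kappa b$, and by the Gaussian otherwise.
\end{proof}

\subsection{Entropy}\label{sec:22}
If $\dim E<\infty$, then $\AAA(E)$ is the algebra of all operators on the Fock space $\FF_E$. Let $S_\rho(E)$ be the von Neumann entropy of $\rho$ on $\AAA(E)$, and $S_\rho(E|E')=S_\rho(E\oplus E')-S_\rho(E')$.

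Given an ordered list of orthogonal subspaces, the Jordan--Wigner transform identifies the Fock space of their sum with a tensor product. For a group of \emph{consecutive} subspaces, it identifies the even fermionic operators with the even operators on the corresponding factors. Thus the marginals of an even state on such groups are ordinary partial traces. It follows that even states satisfy subadditivity, the triangle inequality, strong subadditivity, and weak monotonicity:
\begin{equation}\label{eq:wm}
S_\rho(E_2|E_1)+S_\rho(E_2|E_3)\ge0.
\end{equation}
Even states on orthogonal subspaces have a product, which we denote by $\otimes$.

Let $\eta(t)=-t\log t-(1-t)\log(1-t)$. We use three standard facts \cite{AF04,W18}.
\begin{itemize}
\item[\textbf{(a)}] If two states on $\C^k\otimes\C^{k'}$ are at trace distance $\epsilon$, the conditional entropies of the first factor differ by at most $C(\epsilon\log k+\sqrt\epsilon)$, whatever $k'$ is.
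\item[\textbf{(b)}] Conditional entropy is concave. Its value at $(1-t)\rho+t\rho'$ exceeds the corresponding average by at most $\eta(t)$.
\item[\textbf{(c)}] $\eta(t)\le bt+e^{-b}$ for all $b>0$.
\end{itemize}

\begin{lem}\label{lem:sub}
Let $E,F$ be subspaces of dimension $n$, with orthogonal projections $e,f$. For every state $\rho$,
\[
|S_\rho(E)-S_\rho(F)|\le Cn^{3/4}\|e-f\|_2^{1/2}.
\]
\end{lem}

\begin{proof}
Choose orthonormal bases with $\lr{e_i,f_j}=\delta_{ij}\cos\phi_i$ and $\phi_i\in[0,\pi/2]$. Then $\sum\phi_i^2\le C\|e-f\|_2^2$. We replace $e_i$ by $f_i$, one vector at a time. The rotation in the plane of $e_i,f_i$ is implemented by an even unitary within $\phi_i$ of the identity, which commutes with the other modes. By \textbf{(a)} with $k=2$, this step changes the entropy by at most $C\sqrt{\phi_i}$. We sum over $i$ and apply H\"older's inequality.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:1}--\ref{thm:3}}
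In this subsection we assume Theorem \ref{thm:4}.

\begin{proof}[Proof of Theorem \ref{thm:1}]
\textbf{1.} Suppose that $0$ is an isolated eigenvalue of $H_\omega$ with finite multiplicity. We first reduce to a pure state. Let $\MM$ be the weak closure of $\AAA$ in the GNS representation, and let $p\in\MM$ be the projection onto $\ker H_\omega$. Let $q$ be minimal among the nonzero even projections of the finite-dimensional algebra $p\MM p$. The even part of $q\MM q$ is $\C q$. Hence its odd part is either zero or spanned by a selfadjoint $u$ with $u^2=q$.

Take two copies of the system, which doubles both Chern numbers. In the first case $q_1q_2$ is an even minimal projection of the doubled algebra, and in the second case $(q_1q_2+iu_1u_2)/2$ is one. A unit vector in its range defines an even pure ground state. The GNS Hamiltonian of this state is a restriction of $H_\omega\otimes1+1\otimes H_\omega$, so $0$ is again isolated with finite multiplicity. We can therefore assume that $\omega$ is pure.

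\textbf{2.} By Kaplansky's density theorem, there is an even selfadjoint local $W$ such that $pWp$ is close to $-|\Omega\rangle\langle\Omega|$. For small $\epsilon>0$, the lowest eigenvalue of $H_\omega+\epsilon W$ is simple and isolated. Its eigenvector has definite parity. Since $H+\epsilon W$ is still a junction, we can assume that $\omega$ is an even gapped ground state.

\textbf{3.} It remains to check \eqref{eq:bulk}. Let $\delta$ be a basis vector at $x$, with $x_2$ large. For $|t|\le\kappa x_2$, the part of $e^{ith_+}\delta$ below height $x_2/2$ has $\ell^1$-norm $O(e^{-\kappa x_2})$. By \eqref{eq:junction} and Duhamel's formula, for such $t$,
\[
c^*(\delta)(t)=c^*(e^{ith_+}\delta)+O(e^{-\kappa x_2}).
\]
Pick a real $\varphi\in C_0^\infty((-\infty,0))$ equal to $1$ on the spectrum of $-|h_+|$. Integrating against the Fourier transform of $\varphi$ gives
\[
0=\varphi(H_\omega)c^*(\delta)\Omega=c^*(P_+\delta)\Omega+O(x_2^{-\infty}).
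\]
The same argument for $c(\delta)$ gives $c((1-P_+)\delta)\Omega=O(x_2^{-\infty})$. The case $x_2\to-\infty$ is identical. Theorem \ref{thm:4} now yields $\Ch(P_+)=\Ch(P_-)$, a contradiction.
\end{proof}

\begin{proof}[Proof of the corollary]
Suppose that $\lambda_k^{(n)}-\lambda_0^{(n)}\ge\gamma>0$ along a subsequence. Choose ground vectors of definite parity. A further subsequence converges to an even ground state $\omega$ of $H$. The vectors $A\Omega$ with $A$ local form a core for $H_\omega$. By Theorem \ref{thm:1}, there is a $(k+1)$-dimensional space of local operators on which $\omega(A^*[H,A])<\gamma\,\omega(A^*A)$ for $A\neq 0$. This inequality persists for large $n$, which contradicts the min-max principle.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:2} and \ref{thm:3}]
We have $\psi_\pm(N_x(P_\pm))=0$, and $N_x(P_\pm)$ is localized at $x$ up to exponential tails.

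If $\psi_+=\psi_-\circ\alpha$, then \eqref{eq:trunc} shows that $\psi_-\circ\alpha_\Hh$ satisfies \eqref{eq:bulk}. Since $\psi_-$ is an even gapped ground state of $d\Gamma(h_-)$, Theorem \ref{thm:2} follows.

For Theorem \ref{thm:3}, write $\psi_\pm=\omega_\pm\circ\alpha_\pm$ and set $\alpha=(\alpha_+)_\Hh\circ(\alpha_-)_{\Z^2\setminus\Hh}$. Let $\pm x_2>0$. By \eqref{eq:trunc}, $\alpha(N_x(P_\pm))$ is within $O(|x_2|^{-\infty})$ of $\alpha_\pm(N_x(P_\pm))$, and of an operator supported within distance $|x_2|/2$ of $x$. Hence $\omega\circ\alpha$ satisfies \eqref{eq:bulk}.
\end{proof}

\subsection{Folding and doubling}\label{sec:24}
The rest of the paper proves Theorem \ref{thm: 4}.\footnote{All the objects introduced from here on are attached to the state $\omega$ of that theorem.}

We fold the plane onto $\Hh$ by the reflection $x_2\mapsto-1-x_2$. This doubles the number of orbitals, which we still call $m$. It preserves the class \eqref{eq:H} and the class of locally generated automorphisms. Let $P$ be the direct sum of $P_+$ and of the reflection of $P_-$. Then
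\[
\nu:=\Ch(P)=\Ch(P_+)-\Ch(P_-),
\]
and we must show that $\nu=0$. Set $Q=\1_\Hh P\1_\Hh$. The assumption \eqref{eq:bulk} becomes
\begin{equation}\label{eq:bulk2}
\omega(N_x(Q))=O(\lr{x_2}^{-\infty}),\qquad x\in\Hh.
\end{equation}

Let $\CC$ be the antilinear automorphism that exchanges $c^*(\delta)$ and $c(\delta)$ for each basis vector $\delta$. Define $\bar\omega(A)=\overline{\omega(\CC A)}$, so that $G_{\bar\omega}=1-G_\omega$. We place $\bar\omega$ on a second layer. Far from the edge, the two layers have complementary Fermi projections, and a local rotation disentangles them. Specifically, set
\[
\theta=\frac\pi2Q,\qquad U=\exp\begin{bmatrix}0&-\theta\\ \theta&0\end{bmatrix}=\begin{bmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{bmatrix}.
\]
The automorphism $\alpha^U:c^*(F)\mapsto c^*(UF)$ is locally generated. For an even state $\rho$ of the first layer, define
\[
\tilde\rho=(\rho\otimes\bar\omega)\circ\alpha^U,\qquad \tau=\tilde\omega.
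\]
Conjugates and products of gapped ground states are gapped ground states. Hence $\tau=\tau_0\circ\alpha'$, where $\tau_0$ is an even gapped ground state and $\alpha'$ is locally generated. In particular, $\tau$ is pure and even.

Call an \emph{excitation} a particle in the first layer or a hole in the second. For a unit vector $f$, the mean number of excitations of $\tilde\rho$ in the two modes $f\oplus0$ and $0\oplus f$ is
\begin{equation}\label{eq:exc}
\lr{f,(\widetilde D_\rho+\widetilde D_\omega)f},\qquad\text{where}\quad\widetilde D_\rho=\cos\theta\,G_\rho\cos\theta+\sin\theta\,(1-G_\rho)\sin\theta .
\end{equation}
We have $Q(1-Q)=\1_\Hh P\1_{\Z^2\setminus\Hh}P\1_\Hh$. Thus, for a basis vector $\delta$ at $x$,
\begin{equation}\label{eq:sin}
\|(\sin\theta-Q)\delta\|+\|(\cos\theta-(1-Q))\delta\|\le C\|Q(1-Q)\delta\|\le Ce^{-\kappa x_2}.
\end{equation}
Together with \eqref{eq:bulk2}, this gives
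\begin{equation}\label{eq:empty}
\tau(\text{number of excitations at }x)=O(\lr{x_2}^{-\infty}).
\end{equation}
In this sense $\tau$ is a state of a chain.

\section{Local tests for a gapped edge}\label{sec:3}

Define the cells $X_j=[j\ell,(j+1)\ell)\times[0,\ell)$, which include both layers. This section proves:

\begin{prop}\label{prop:tests}
There are even operators $0\le p_j\le1$, supported in $X_{j-2}\cup\dots\cup X_{j+2}$, with the following properties. First, $\tau(p_j)=\Ol$. Second, for every $n\geq 7$ and every even state $\rho$ of the two layers,
\begin{equation}\label{eq:tests}
S_\rho(X_0\cup\dots\cup X_{n-1})\le C\ell^2\sum_{j=3}^{n-4}\rho(p_j)+C\ell^2+n\,\Ol.
\end{equation}
\end{prop}

It is essential that \eqref{eq:tests} is linear in $\rho(p_j)$. Continuity of the entropy would only give square roots, which do not suffice in \S\ref{sec:42}.

\subsection{Decoupling}
Our first goal is to show that an interval of the chain is independent, in norm, of everything beyond a buffer. We start by transferring Lemma \ref{lem:clust} to $\tau$. The error due to the tails of $\alpha'$ must not grow with the number of terms.

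\begin{lem}\label{lem:rank}
There is $\kappa_0>0$ with the following property. Fix $M>0$. Let $X\subset\Hh$ be a rectangle of length at most $M\ell$ and height at most $\ell$. Let $\ell^{1/4}\le b\le\ell$ and $Z=\{d(\cdot,X)>b\}$. If $W=\sum_iA_iW_i$ with $A_i\in\AAA(X)$ and $W_i\in\AAA(Z)$, then
\[
|\tau(W)-(\tau_X\otimes\tau_Z)(W)|\le\Ol\|W\|+C\ell^2e^{-\kappa_0b}\sum_i\|A_i\|\|W_i\|.
\]
\end{lem}

\begin{proof}
Let $X'=\{d(\cdot,X)\le b/3\}$, $Z'=\{d(\cdot,X)>2b/3\}$ and $V=X'\cup Z'$. Set $\tau'=\tau_0\circ\alpha'_V$. By \eqref{eq:trunc}, $\tau$ and $\tau'$ are $\Ol$-close in norm on $\AAA(X\cup Z)$. So are $\tau_X\otimes\tau_Z$ and $\tau'_X\otimes\tau'_Z$. A square contained in $V$ lies in $X'$ or in $Z'$, hence $\alpha'_V$ preserves $\AAA(X')$ and $\AAA(Z')$. We conclude by applying Lemma \ref{lem:clust} to each $\tau'(A_iW_i)$.
\end{proof}

By \eqref{eq:empty}, the entropy of $\tau$ at a site $x$ is $O(\lr{x_2}^{-\infty})$. By the triangle inequality, each interval $I\subset\Z$ has an entropy $S(I)$ such that
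\begin{equation}\label{eq:SI}
S_\tau(I\times[0,r))=S(I)+|I|\,O(r^{-\infty}).
\end{equation}
The sequence $S(k)=\sup_{|I|\le k}S(I)$ is finite and subadditive. Let $s=\lim S(k)/k$.

\begin{lem}\label{lem:typ}
Fix $M,\epsilon>0$. For $\ell$ large and $|I|\le M\ell$, there is an even projection $\Pi\in\AAA(I\times[0,\ell))$ with $\rk\Pi\le e^{(Ms+\epsilon)\ell}$ and $\tau(1-\Pi)=\Ol$.
\end{lem}

\begin{proof}
\textbf{1.} Fix $k$ with $M(S(k)+1)/k\le Ms+\epsilon/2$. Split $I$ into $n\le M\ell/k+1$ intervals $I_i$ of length at most $k$, and let $r=\lfloor\ell^{1/8}\rfloor$. Let $\varrho_i$ be the average of the density matrix of $\tau$ on $I_i\times[0,r)$ and of the maximally mixed one. The operators $Y_i=-\log\varrho_i$ are even and commute. Moreover, by \eqref{eq:SI},
\[
0\le Y_i\le Cr,\qquad \tau(Y_i)\le S_\tau(I_i\times[0,r))+\log2\le S(k)+1.
\]

\textbf{2.} Expand the moment of order $2p$ of $\sum_i(Y_i-\tau(Y_i))$. If one factor is at distance more than $\ell^{1/4}$ from all the others, the corresponding term is $\Ol$ by Lemma \ref{lem:rank}. In the remaining terms the factors form at most $p$ clusters, so there are $O(\ell^{5p/4})$ such terms. Each is $O(\ell^{p/4})$. By Markov's inequality, the probability that $\sum Y_i>(Ms+\epsilon)\ell$ is $O(\ell^{-p/2})$, for every $p$.

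\textbf{3.} Since $\Tr e^{-\sum Y_i}=1$, the spectral projection of $\sum Y_i$ on $[0,(Ms+\epsilon)\ell]$ has rank at most $e^{(Ms+\epsilon)\ell}$. We multiply it by the rank-one projection onto the absence of excitations in $I\times[r,\ell)$, and use \eqref{eq:empty}.
\end{proof}

\begin{lem}\label{lem:dec}
Fix $M>0$. Let $I^+$ be an interval of length at most $M\ell$ that contains the $\ell$-neighborhood of an interval $I$. Set $X=I\times[0,\ell)$, $X^+=I^+\times[0,\ell)$ and $O=\Hh\setminus X^+$. Then
\begin{gather}
\|\tau_{X\cup O}-\tau_X\otimes\tau_O\|=\Ol,\label{eq:dec}\\
S_\tau(X^+)+S_\tau(X)=S_\tau(X^+\setminus X)+\Ol.\label{eq:A0}
\end{gather}
\end{lem}

\begin{proof}
\textbf{1.} We first prove \eqref{eq:dec} when $|I|\le M_0\ell$, where $M_0>0$ satisfies $2M_0s<\kappa_0$. Lemma \ref{lem:typ} provides $\Pi\in\AAA(X)$ with $(\rk\Pi)^2\le e^{(\kappa_0-\kappa)\ell}$. Let
\[
Z=\{d(\cdot,X)>\ell\},\qquad Y=\{x:\ d(x,X)\le\ell,\ x_2\ge\ell\},
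\]
so that $O\subset Y\cup Z$. Let $\Pi_Y$ be the rank-one projection onto the absence of excitations in $Y$. Both $\Pi$ and $\Pi_Y$ have expectation $1-\Ol$, in $\tau$ and in $\tau_X\otimes\tau_{Y\cup Z}$.

Let $W\in\AAA(X\cup Y\cup Z)$ with $\|W\|\le1$. We have $\Pi\Pi_YW\Pi_Y\Pi=\Pi_YW'$, where $W'\in\Pi\AAA(X\cup Z)\Pi$ and $\|W'\|\le1$. In both states, $W$ and $W'$ have the same expectation up to $\Ol$. Expand $W'$ in matrix units of $\Pi\AAA(X)\Pi$ of definite parity. This gives $(\rk\Pi)^2$ terms, with coefficients in the unit ball of $\AAA(Z)$. Lemma \ref{lem:rank} with $b=\ell$ yields \eqref{eq:dec}.

\textbf{2.} We show that \eqref{eq:dec} implies \eqref{eq:A0}. Let $B=X^+\setminus X$. The GNS space of $\tau$ factors as $\FF_B\otimes\FF_X\otimes\KK$, with Jordan--Wigner transforms taken in this order. The cyclic vector has finite Schmidt rank with respect to $\KK$; denote its marginals by $\varrho$. Since $\tau$ is pure, the even part of $\AAA(X\cup O)$ is weakly dense in the even operators on $\FF_X\otimes\KK$. Since $\tau$ is even, \eqref{eq:dec} means that
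\begin{equation}\label{eq:dec2}
\|\varrho_{X\KK}-\varrho_X\otimes\varrho_\KK\|_1=\Ol.
\end{equation}
By \textbf{(a)}, the mutual information of $X$ and $\KK$ is $\Ol$. By purity, it equals $S_\tau(X)+S_\tau(X^+)-S_\tau(B)$.

\textbf{3.} Apply Steps 1 and 2 with $|I|\le M_0\ell$ and with buffers of length exactly $\ell$. Together with subadditivity and \eqref{eq:SI}, this gives
\[
S(2\ell+\lfloor M_0\ell\rfloor)\le2S(\ell)+\Ol.
\]
We divide by $\ell$ and let $\ell\to\infty$. Then $(2+M_0)s\le2s$, hence $s=0$. So $M_0$ can be arbitrary, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tests}}\label{sec:32}
For an even state $\rho$, define
\[
\Delta_j(\rho)=S_\rho(X_j|X_{j-1})+S_\rho(X_j|X_{j+1}).
\]

\textbf{1.} We claim that $\Delta_j(\tau)=\Ol$. Take $j=2$, and write $S(12)$ for $S_\tau(X_1\cup X_2)$, and so on. Then
\[
\Delta_2(\tau)=\big[S(1234)+S(23)-S(1)-S(4)\big]-\big[S(1234)+S(3)-S(12)-S(4)\big].
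\]
By \eqref{eq:A0}, the first bracket is $S(14)-S(1)-S(4)+\Ol\le\Ol$. Likewise, the second is $S(124)-S(12)-S(4)+\Ol$. This is $\Ol$, by \textbf{(a)} and by \eqref{eq:dec} with $X=X_4$. The claim follows, since $\Delta_j\ge0$ by \eqref{eq:wm}.

\textbf{2.} Let $X=X_{j-1}\cup X_j\cup X_{j+1}$ and $B=X_{j-2}\cup X_{j+2}$. Let $\phi\in\FF_X\otimes\KK_1$ be a purification of $\varrho_X$. By \eqref{eq:dec2} and Uhlmann's theorem \cite{W18}, there is an isometry $V:\FF_B\to\KK_1\otimes\KK_2$ that maps the cyclic vector of $\tau$ within $\Ol$ of $\phi\otimes\phi'$, for some unit vector $\phi'\in\KK_2\otimes\KK$. Set $q=|\phi\rangle\langle\phi|\otimes1_{\KK_2}$. We define $p_j$ as the even part of $1-V^*qV\in\AAA(X\cup B)$. Then $0\le p_j\le1$ and $\tau(p_j)=\Ol$.

\textbf{3.} Let $\rho$ be even and $t=\rho(p_j)$. Let $\xi$ be the image under $V$ of the density matrix of $\rho$ on $X\cup B$. Then $\Tr(q\xi)=1-t$, and
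\[
\tfrac12\xi+\tfrac12(2q-1)\xi(2q-1)=q\xi q+(1-q)\xi(1-q).
\]
We take marginals on $\FF_X$. For some density matrices $\rho'$ and $\rho''$, this gives
\[
\tfrac12\rho_X+\tfrac12\rho'=(1-t)\tau_X+t\rho''.
\]
View $\Delta_j$ as a function of density matrices on the tensor product of the three cells. It is concave, nonnegative, and bounded by $C\ell^2$. By \textbf{(b)},
\[
\tfrac12\Delta_j(\rho)\le\Delta_j\big((1-t)\tau_X+t\rho''\big)\le\Delta_j(\tau)+C\ell^2t+2\eta(t).
\]
Using Step 1 and \textbf{(c)} with $b=\ell$, we obtain $\Delta_j(\rho)\le C\ell^2\rho(p_j)+\Ol$.

\textbf{4.} Expand the entropy of $X_0\cup\dots\cup X_{n-1}$ with the chain rule, once from the left and once from the right. By strong subadditivity,
\[
2S_\rho(X_0\cup\dots\cup X_{n-1})\le\sum_{j=3}^{n-4}\Delta_j(\rho)+C\ell^2.
\]
This proves \eqref{eq:tests}.\qed

\section{The heat current}\label{sec:4}

We now return to a single layer and complete the proof of Theorem \ref{thm:4}. Set
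\[
n=2^\ell,\qquad L=n\ell,\qquad R_i=[0,L)\times[0,i\ell),\qquad R=R_6.
\]
We write $a\approx b$ when $|a-b|\le L\,\Ol$, and $a\lesssim b$ when $a\le b+L\,\Ol$. With this convention, any contribution from the two ends of $R$ that is polynomial in $\ell$ is negligible.

\subsection{A Gibbs state}\label{sec:41}
For $3\le j\le n-4$, let $B_j=[(j-3)\ell,(j+4)\ell)\times[0,2\ell)\subset R_2$. We average the test $p_j$ over the second layer:
\[
v_j=(\mathrm{id}\otimes\bar\omega)\big(\alpha^U_{B_j}(p_j)\big).
\]
This is an even operator of the first layer, supported in $B_j$, with $0\le v_j\le1$. By \eqref{eq:trunc},
\begin{equation}\label{eq:v}
\rho(v_j)=\tilde\rho(p_j)+\Ol\quad\text{for all even }\rho;\qquad\text{in particular, }\ \omega(v_j)=\Ol.
\end{equation}

Let $Q_R=\1_RP\1_R$ and $T_R=\1_R-2Q_R$, acting on $\ell^2(R,\C^m)$. Write $N_x=N_x(Q_R)$. From \eqref{eq:N}, for $Y\subset R$,
\begin{equation}\label{eq:sumN}
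\sum_{x\in Y}N_x=d\Gamma\big(\tfrac12\{T_R,\1_Y\}\big)+\text{constant}.
\end{equation}
For $\beta\in\{\sqrt\ell,2\sqrt\ell\}$, we define an operator and a state on $\AAA(R)$:
\begin{equation}\label{eq:K}
K=\ell^3\sum_jv_j+\beta\sum_{x\in R\setminus R_1}N_x,\qquad\rho=\frac{e^{-K}}{\Tr e^{-K}}.
\end{equation}
The state $\rho$ is even. We extend it to $\Hh$ by the Fock vacuum outside $R$.

\subsection{The bottom edge freezes}\label{sec:42}
We will compare $\rho$ with a state that equals $\omega$ in the lower part of $R$. A sharp horizontal cut would create entropy and energy proportional to $L$. We cut instead along a subspace that is almost invariant under $Q$.

\begin{lem}\label{lem:e}
There is an orthogonal projection $e$ with $\1_{R_3}\le e\le\1_{R_5}$ and $\|[e,Q]\|_2^2\le CLe^{-\kappa\ell}$.
\end{lem}

\begin{proof}
Let $\chi_0=\1_{x_2<4\ell}$ and $A_0=P\chi_0P+(1-P)\chi_0(1-P)$, on the whole plane. Then $0\le A_0\le1$, $[A_0,P]=0$, and
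\[
|(A_0-\chi_0)(x,y)|\le Ce^{-\kappa|x-y|-\kappa|x_2-4\ell|}.
\]
Set $A=\1_{R_3}+\1_{R_5\setminus R_3}A_0\1_{R_5\setminus R_3}$. Both $[\1_\Hh A_0\1_\Hh,Q]$ and $A-\1_{R_5}A_0\1_{R_5}$ have kernels bounded by $Ce^{-\kappa\ell-\kappa|x-y|}$. Away from the two ends of $R$, the kernel of $[A,Q]$ is therefore exponentially small, and
\[
\|[A,Q]\|_2^2\le C\ell+CL\ell e^{-\kappa\ell}.
\]
We pass to a projection by Connes' averaging trick \cite{C76}. In an eigenbasis of $A$, with eigenvalues $a_i$,
\[
\int_0^1\big\|[\1_{(t,\infty)}(A),Q]\big\|_2^2\,dt=\sum_{i,j}|a_i-a_j||Q_{ij}|^2\le\|[A,Q]\|_2\sqrt{2\rk A}.
\]
Since $\rk A\le C\ell L$, the projection $e=\1_{(t,\infty)}(A)$ works for some $t\in(0,1)$.
\end{proof}

\begin{lem}\label{lem:frozen}
We have $\displaystyle\sum_j\rho(v_j)+\sum_{x\in R_3\setminus R_1}\rho(N_x)\approx0$.
\end{lem}

\begin{proof}
\textbf{1.} Let $e'=e-\1_{R_1}$ and $e''=\1_R-e$. Denote the ranges of $e,e',e''$ by $E,E',E''$. For a state $\mu$, set
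\[
D_\mu=(1-Q_R)G_\mu(1-Q_R)+Q_R(1-G_\mu)Q_R\ \ge0,
\]
so that $\mu(N_x)=\Tr(\1_xD_\mu)$. By \eqref{eq:sin}, replacing $\sin\theta$ or $Q$ by $Q_R$ on $R_5\setminus R_1$ makes an error $\approx0$ in trace norm. The same holds for $\cos\theta$ and $1-Q_R$. With \eqref{eq:bulk2}, we deduce
\begin{equation}\label{eq:DD}
\Tr(e'\widetilde D_\rho)\approx\Tr(e'D_\rho),\qquad \Tr(e'\widetilde D_\omega)\approx\Tr(e'D_\omega)\approx0.
\end{equation}

\textbf{2.} Let $\rho'$ be the product of $\omega$ on $\AAA(E)$ and $\rho$ on $\AAA(E'')$. Then
\[
S_{\rho'}(R)\ge S_\rho(E'')\ge S_\rho(R)-S_\rho(E).
\]
The Gibbs variational principle gives $\rho(K)-\rho'(K)\le S_\rho(E)$.

We compute the left side. Since $v_j\in\AAA(E)$, we have $\rho'(v_j)=\omega(v_j)=\Ol$. By \eqref{eq:sumN}, the quadratic part of $K$ is $\beta\,d\Gamma(k'+k'')$, with $k'=\frac12\{T_R,e'\}$ and $k''=\frac12\{T_R,e''\}$. Lemma \ref{lem:e} and the Cauchy--Schwarz inequality give $\|[e,T_R]\|_1\approx0$. Hence, in trace norm, $k'\approx ek'e$ and $k''\approx e''k''e''$. Since $G_{\rho'}=eG_\omega e+e''G_\rho e''$,
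\[
\Tr\big((k'+k'')(G_\rho-G_{\rho'})\big)\approx\Tr\big(k'(G_\rho-G_\omega)\big)=\Tr\big(e'(D_\rho-D_\omega)\big).
\]
Using \eqref{eq:DD}, we obtain
\begin{equation}\label{eq:lower}
\ell^3\sum_j\rho(v_j)+\beta\Tr(e'D_\rho)\lesssim S_\rho(E).
\end{equation}

\textbf{3.} We now bound $S_\rho(E)$ from above. Duhamel's formula gives $\|[e\oplus e,U]\|_2\le C\|[e,Q]\|_2$. By Lemmas \ref{lem:sub} and \ref{lem:e},
\[
S_\rho(E)\le S_{\rho\otimes\bar\omega}(E\oplus E)\approx S_{\rho\otimes\bar\omega}\big(U(E\oplus E)\big)=S_{\tilde\rho}(E\oplus E).
\]
By subadditivity, this is at most $S_{\tilde\rho}(X_0\cup\dots\cup X_{n-1})+S_{\tilde\rho}(E'\oplus E')$. Proposition \ref{prop:tests} and \eqref{eq:v} control the first term. We bound the second mode by mode, using \eqref{eq:exc}, \eqref{eq:DD} and \textbf{(c)} with $b=\beta/2$. The result is
\begin{equation}\label{eq:upper}
S_\rho(E)\lesssim C\ell^2\sum_j\rho(v_j)+\frac\beta2\Tr(e'D_\rho).
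\end{equation}
For $\ell$ large, the right side of \eqref{eq:upper} is at most half of the left side of \eqref{eq:lower}. Hence both $\sum\rho(v_j)$ and $\Tr(e'D_\rho)$ are $\approx0$. This completes the proof, because $e'\ge\1_{R_3\setminus R_1}$.
\end{proof}

\subsection{The top edge is free}
Let $T$ be the restriction of $1-2P$ to the half-plane $\{x_2<6\ell\}$. Note that $T_R=\1_RT\1_R$. Let $F_\beta(\lambda)=(1+e^{\beta\lambda})^{-1}$.

\begin{lem}\label{lem:kms}
Let $x,y\in R$, with $y_2\ge11\ell/4$ and $L/8\le y_1\le7L/8$. Then
\[
G_\rho(x,y)=F_\beta(T)(x,y)+\Ol.
\]
\end{lem}

\begin{proof}
\textbf{1.} If $[K,A]=\lambda A$, then $\rho(AW)=(1+e^\lambda)^{-1}\rho(\{A,W\})$ for all $W$. Moreover,
\begin{equation}\label{eq:fermi}
\frac1{1+e^\lambda}=\frac12-\int_0^\infty\frac{\sin\lambda t}{\sinh\pi t}\,dt.
\end{equation}
Write $A(t)=e^{itK}Ae^{-itK}$. By linearity, for all $A$ and $W$,
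\begin{equation}\label{eq:kms}
\rho(AW)=\frac12\rho(\{A,W\})-\int_0^\infty\frac{\rho(\{A(t)-A(-t),W\})}{2i\sinh\pi t}\,dt.
\end{equation}

\textbf{2.} Let $\delta,\delta'$ be basis vectors at $y,x$, and let $f_t=e^{it\beta T}\delta$. We have $|f_t(z)|\le Ce^{C\beta|t|-\kappa|z-y|}$. So there is $t_0\ge\kappa\sqrt\ell$ such that, for $|t|\le t_0$, the part of $f_t$ at distance more than $\ell/4$ from $y$ has $\ell^1$-norm $O(e^{-\kappa\ell})$. The $v_j$ are even and supported in $R_2$, and each site meets at most $7$ of them. With \eqref{eq:sumN}, this gives
\[
[K,c^*(\1_Rf_t)]=c^*(\1_R\beta Tf_t)+O(e^{-\kappa\ell}),\qquad|t|\le t_0.
\]
By Duhamel's formula, $c^*(\delta)(t)=c^*(\1_Rf_t)+O(|t|e^{-\kappa\ell})$ for these times. We insert this in \eqref{eq:kms}, with $A=c^*(\delta)$ and $W=c(\delta')$. The times $t\ge t_0$ contribute $O(e^{-\pi t_0})$. Since $\{c^*(\1_Rf_t),c(\delta')\}=\lr{\delta',e^{it\beta T}\delta}$, the lemma follows from \eqref{eq:fermi}.
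\end{proof}

\subsection{Conclusion}
We recall the one-particle bulk-edge correspondence \cite{EG02,EGS05}. It applies to $1-2P$, which has an exponentially decaying kernel and the spectral gap $(-1,1)$. Let $\Lambda=\1_{x_1\ge a}$ and $\varphi\in C_0^\infty((-1,1))$. Then $[T,\Lambda]\varphi(T)$ is trace-class, and
\begin{equation}\label{eq:EG}
2\pi\,\big|\Tr\big(i[T,\Lambda]\varphi(T)\big)\big|=|\nu|\cdot\Big|\int_\R\varphi\Big|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:4}]
\textbf{1.} Assign the position $j\ell$ to $v_j$, and the position $x_1$ to $N_x$. Call a term of $K$ \emph{frozen} if it appears in Lemma \ref{lem:frozen}. By averaging, there is an integer $a\in[L/4,3L/4]$ such that every frozen term with position within $20\ell$ of $a$ has expectation $\Ol$. We can choose the same $a$ for both values of $\beta$.

Write $K=K_<+K_>$, where $K_>$ collects the terms with position at least $a$. Since $\rho$ commutes with $K$, no energy flows through the cut:
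\begin{equation}\label{eq:bloch}
\rho\big(i[K_<,K_>]\big)=\rho\big(i[K,K_>]\big)=0.
\end{equation}

\textbf{2.} Expand \eqref{eq:bloch} as a sum over pairs of terms. The $v_j$ have horizontal extent $7\ell$, and the $N_x$ have exponential tails. Hence the pairs with a member at distance more than $20\ell$ from $a$ contribute $\Ol$ in total. The number of other pairs is polynomial in $\ell$. For $A\ge0$ and $W$ selfadjoint,
\[
|\rho([A,W])|\le2\rho(A)^{1/2}\|A\|^{1/2}\|W\|,
\]
so those with a frozen member also contribute $\Ol$. Only the pairs $N_x,N_y$ with $x,y\in R\setminus R_3$ remain. Let $\chi=\1_{x_2\ge3\ell}$. By \eqref{eq:sumN},
\[
\Tr(\JJ_RG_\rho)=\Ol,\qquad\JJ_R=\frac i4\Big[\{T_R,\chi(1-\Lambda)\},\{T_R,\chi\Lambda\}\Big].
\]

Define $\JJ$ like $\JJ_R$, with $T$ in place of $T_R$. The kernels of $\JJ$ and $\JJ_R$ decay exponentially, in both variables, away from the segment $\{a\}\times[3\ell,6\ell)$. In particular $\|\JJ\|_1\le C\ell$. The absolute values of the entries of $\JJ-\JJ_R$ sum to $\Ol$. Lemma \ref{lem:kms} then gives
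\begin{equation}\label{eq:zero}
\Tr\big(\JJ F_\beta(T)\big)=\Ol,\qquad\beta\in\{\sqrt\ell,2\sqrt\ell\}.
\end{equation}

\textbf{3.} The operator $\JJ$ does not depend on $\beta$. We subtract the two instances of \eqref{eq:zero}, which removes the contribution of the filled bulk states. The function $F_{\sqrt\ell}-F_{2\sqrt\ell}$ is $O(e^{-\sqrt\ell/4})$ outside $[-1/4,1/4]$. Let $\varphi_0$ be its product with a fixed smooth cutoff, equal to $1$ on this interval and supported in $[-1/2,1/2]$. Then
\begin{equation}\label{eq:zero2}
\Tr\big(\JJ\varphi_0(T)\big)=\Ol.
\end{equation}

Replacing $\chi$ by $1$ turns $\JJ$ into $\JJ_\infty=\frac i2[T^2,\Lambda]$. The kernel of $\JJ-\JJ_\infty$ decays exponentially away from the half-line $\{x_1=a,\ x_2\le3\ell\}$. The kernel of $1-T^2$ decays exponentially away from the line $x_2=6\ell$. Both also decay exponentially off the diagonal. Hence
\[
\|(\JJ-\JJ_\infty)(1-T^2)\|_1=\Ol.
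\]
Since $\varphi_0(\lambda)/(1-\lambda^2)$ is uniformly bounded, we can replace $\JJ$ by $\JJ_\infty$ in \eqref{eq:zero2}. By cyclicity of the trace,
\[
\Tr\big(i[T,\Lambda]\,T\varphi_0(T)\big)=\Ol.
\]

\textbf{4.} We have $\int_0^\infty\lambda F_\beta(\lambda)\,d\lambda=\pi^2/(12\beta^2)$, and $F_{\sqrt\ell}-F_{2\sqrt\ell}$ is odd. Therefore
\[
\int_\R\lambda\varphi_0(\lambda)\,d\lambda=\frac{\pi^2}{8\ell}+\Ol.
\]
We apply \eqref{eq:EG} with $\varphi(\lambda)=\lambda\varphi_0(\lambda)$ and obtain
\[
\frac{\pi|\nu|}{16\,\ell}=\Ol.
\]
Letting $\ell\to\infty$ gives $\nu=0$. This completes the proof.
\end{proof}

\end{document}
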